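\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\Spl}{\mathsf S}
\newcommand{\Mer}{\mathsf M}
\newcommand{\UB}{\mathrm{UB}}
\newcommand{\LB}{\mathrm{LB}}

\title[Fibonacci and golden mean superdiffusivity]{Coupled stochastic Burgers equations:\\
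Fibonacci and golden mean superdiffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the stationary solution of the one-dimensional system
\[
\partial_t\phi_a=(\nu\,\partial_x^2\phi)_a-\partial_x\Big(v_a\phi_a+\sum_{b,c}G_{abc}\phi_b\phi_c\Big)
+\partial_x(\sqrt{2\nu}\,\xi)_a,\qquad a=1,\dots,N,
\]
with distinct velocities $v_a$, symmetric couplings $G_{abc}$, and $G_{aaa}=0$.
Mode-coupling theory predicts that the dynamical exponent $z_a$ of each component is either
a ratio of consecutive Fibonacci numbers or the golden mean, according to which of the
$G_{abb}$ vanish. We prove this for every $N$ and for fixed couplings of any size, uniformly in
the ultraviolet cut-off. The Fourier mode $k$ of $\phi_a$ relaxes in time $|k|^{-z_a+o(1)}$, and the
bulk diffusivity grows like $t^{2-z_a+o(1)}$ in the sense of Laplace transforms. In particular all
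the Fibonacci ratios occur, and an explicit system of two equations has dynamical exponent
$(1+\sqrt5)/2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A one-dimensional system with $N$ conservation laws has, close to equilibrium, $N$ normal modes,
each travelling at its own velocity. In nonlinear fluctuating hydrodynamics \cite{vB,Spo} these modes
are described by the coupled stochastic Burgers equations
\begin{equation}\label{e:formal}
\partial_t\phi_a=(\nu\,\partial_x^2\phi)_a-\partial_x\Big(v_a\phi_a+\sum_{b,c}G_{abc}\phi_b\phi_c\Big)
+\partial_x(\sqrt{2\nu}\,\xi)_a,\qquad a=1,\dots,N.
\end{equation}
Here $\nu$ is a diffusion matrix, the $\xi_a$ are independent space-time white noises, and $G$ comes
from the second order expansion of the currents. The correlations of $\phi_a$ form a peak that moves
with velocity $v_a$ and has width $t^{1/z_a}$. The number $z_a$ is called the dynamical exponent.

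For a single equation there are two cases: $z=2$ if $G=0$, and the KPZ value $z=3/2$ otherwise.
Systems are expected to be much richer. For two components, Spohn and Stoltz \cite{SS} and Popkov,
Schmidt and Sch\"utz \cite{PSS} found from mode-coupling theory a class in which both exponents equal the
golden mean. Popkov, Schadschneider, Schmidt and Sch\"utz \cite{PSSS1,PSSS2} then gave the
general rule. If the velocities are distinct and $\cI_a:=\{b:G_{abb}\neq0\}$, their prediction is that
$z_a=3/2$ when $a\in\cI_a$, and that otherwise
\begin{equation}\label{e:z}
z_a=\min\Big\{2,\ \min_{b\in\cI_a}\Big(1+\frac1{z_b}\Big)\Big\},
\end{equation}
with $\min\emptyset=\infty$. This rule generates the \emph{Fibonacci family}
$2,\frac32,\frac53,\frac85,\frac{13}8,\dots$, together with its limit $(1+\sqrt5)/2$. Its derivation,
recalled in Appendix~\ref{app:heur}, assumes that four-point functions factorise. It is
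supported by simulations of lattice gases.

The published rigorous results concern the beginning of this list. The exponent $3/2$ of the scalar
equation was obtained in \cite{BQS}, through the Cole--Hopf transform. A mode with $z=3/2$ driven by a
diffusive mode was derived in \cite{JKO,BGJ} for harmonic chains with conservative noise, where the
equations for the covariances close. For a nonlinear model with two conservation laws, \cite{BG} proves
superdiffusive bounds that do not match. In weakly asymmetric regimes, modes with different velocities
were shown to decouple in \cite{ABGS,CGMO}. The result closest to ours in scope is that of Doyon
\cite{Doy}, who recovers the Fibonacci sequence as one-sided bounds under assumptions on the clustering of
dynamical correlation functions. We know of no earlier proof of the golden mean exponent, or of the
whole sequence, for any system of conservation laws.

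In this article we prove \eqref{e:z} for all systems \eqref{e:formal} with distinct velocities,
symmetric $G$ and no KPZ mode. The couplings are fixed and need not be small.

The idea of the proof comes from the work of Cannizzaro, Erhard and Toninelli \cite{CET} on the
anisotropic KPZ equation, which in turn builds on \cite{LQSY,Yau}. There, the effective damping on each
Wiener chaos is bounded from above and below by Fourier multipliers. Bounds on the $(n+1)$-th chaos give
better bounds on the $n$-th, and the iteration approaches the solution of the mode-coupling equation.
This method and its refinements \cite{CMT,CKM,Mou} have determined logarithmic corrections in
the critical dimension two. For asymmetric exclusion in dimension one it gave bounds of order
$t^{1/4}$ and $t^{1/2}$ on the diffusivity \cite{LQSY}, whereas the true order is $t^{1/3}$.

Our observation is that the iteration does converge in dimension one when there is no KPZ mode.
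Because the velocities differ, a mode of wave number $k$ is damped by modes of much larger wave
number. This separation of scales keeps the off-diagonal terms under control. The price is that the
dominant part of the generator is now the antisymmetric transport term, so that the monotonicity of the
inverse of positive operators, on which \cite{CET} relies, cannot be used in the same way. We
work instead with a seminorm which measures the spectral density of an observable, and we improve an
upper and a lower bound together.

\subsection{The equations and the main results}

The following is assumed throughout.

\begin{assumption}\label{a:main}
The matrix $\nu$ is symmetric and positive definite. The velocities $v_1,\dots,v_N\in\R$ are distinct.
The real array $G_{abc}$ is symmetric in its three indices, and $G_{aaa}=0$ for all $a$.
\end{assumption}

Symmetry of $G$ is the usual trilinear condition under which white noise is invariant \cite{FH,GP}. It leaves the
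entries $G_{abb}$, $a\ne b$, free, so that every family of sets $\cI_a\not\ni a$ is allowed. The
right hand side of \eqref{e:z} defines a contraction of $[3/2,2]^N$ for the supremum norm. From now on
$z=(z_a)_a$ denotes its unique fixed point.

We regularise \eqref{e:formal} as follows. Let $L,\Lambda\ge1$, and let $\Pi$ be the projection
of functions on the torus $\R/L\Z$ onto the Fourier modes $|q|\le\Lambda$. We study the solution
$\phi=\Pi\phi$ of
\begin{equation}\label{e:reg}
\partial_t\phi_a=(\nu\,\partial_x^2\phi)_a-\partial_x\Big(v_a\phi_a+\sum_{b,c}G_{abc}\Pi(\phi_b\phi_c)\Big)
+\partial_x\Pi(\sqrt{2\nu}\,\xi)_a
\end{equation}
started from the image under $\Pi$ of $N$ independent standard spatial white noises. This is a stationary
finite-dimensional diffusion, and $\E$ denotes its expectation. Our estimates are uniform in $\Lambda$
and in large $L$. They therefore pass to any pointwise limit of the quantities below as the volume grows or the
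cut-off is removed.

The first observable is the bulk diffusivity, defined by the Green--Kubo formula
\[
D_a(t):=\nu_{aa}+\frac1{2t}\E\Big[\Big(\int_0^tJ_a(\phi_s)\,\dd s\Big)^2\Big],\qquad
J_a:=L^{-1/2}\sum_{b,c}G_{abc}\int_0^L\big(\phi_b\phi_c-\E[\phi_b\phi_c]\big)\,\dd x .
\]
We consider its average over times of order $1/\lambda$,
\[
\cD_a(\lambda):=\lambda^2\int_0^\infty e^{-\lambda t}\,tD_a(t)\,\dd t .
\]

\begin{theorem}\label{t:D}
For every $\eps>0$ there is $C=C(\eps,\nu,v,G)$ such that for all $a$, $\lambda\in(0,1]$,
$L\ge\lambda^{-2}$ and $\Lambda\ge1$,
\[
C^{-1}\lambda^{z_a-2+\eps}\le\cD_a(\lambda)\le C\lambda^{z_a-2-\eps}.
\]
\end{theorem}

The second result identifies $z_a$ as the dynamical exponent. For $k\in\frac{2\pi}L\Z$ let
\[
\hat\phi_a(k,t):=L^{-1/2}\int_0^L\phi_a(x,t)e^{-\ii kx}\,\dd x,\qquad
S_a(k,t):=\E\big[\hat\phi_a(k,t)\overline{\hat\phi_a(k,0)}\big],
\]
and define the relaxation time $\tau_a(k):=\int_0^\infty|S_a(k,t)|^2\,\dd t$.

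\begin{theorem}\label{t:S}
For every $\eps>0$ there is $C=C(\eps,\nu,v,G)$ such that for all $a$, all $L,\Lambda\ge1$ and all
$k\in\frac{2\pi}L\Z$ with $L^{-1/2}\le|k|\le1/C$,
\begin{equation}\label{e:persist}
\E\big|e^{\ii v_akt}\hat\phi_a(k,t)-\hat\phi_a(k,0)\big|^2\le C\big(t+|k|^{-1}\big)|k|^{z_a-\eps},
\qquad t\ge0,
\end{equation}
and
\begin{equation}\label{e:tau}
C^{-1}|k|^{-z_a+\eps}\le\tau_a(k)\le C|k|^{-z_a-\eps}.
\end{equation}
\end{theorem}

Suppose that time is measured in units of $|k|^{-z'}$ and that $k\to0$. If $z'<z_a$, then by
\eqref{e:persist} the mode is frozen in the frame moving with velocity $v_a$. If $z'>z_a$, then by
\eqref{e:tau} its correlation function tends to zero in $L^2(\dd t)$, in every frame. Hence $z_a$ is the only
exponent for which a non-trivial scaling limit is possible.

\begin{corollary}\label{c:main}
\emph{(i)} If no $\cI_a$ is empty, Theorems \ref{t:D} and \ref{t:S} hold with $z_a=(1+\sqrt5)/2$ for all
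$a$. This applies to
\begin{align*}
\partial_t\phi_1&=\partial_x^2\phi_1-\partial_x\big(v_1\phi_1+A\phi_2^2+2B\phi_1\phi_2\big)+\sqrt2\,\partial_x\xi_1,\\
\partial_t\phi_2&=\partial_x^2\phi_2-\partial_x\big(v_2\phi_2+B\phi_1^2+2A\phi_1\phi_2\big)+\sqrt2\,\partial_x\xi_2,
\end{align*}
whenever $v_1\ne v_2$ and $AB\ne0$.

\emph{(ii)} If $\cI_1=\emptyset$ and $\cI_a=\{a-1\}$ for $2\le a\le N$, they hold with
$z_a=F_{a+2}/F_{a+1}$, where $F_1=F_2=1,\,F_3=2,\dots$ are the Fibonacci numbers.
\end{corollary}

\begin{remark}
Mode-coupling theory also predicts the shape of the peaks, which for $z_a<2$ should be given by
$z_a$-stable laws \cite{PSSS2}. We determine the exponents only. We do not prove convergence to these laws or
exclude corrections smaller than any power. Systems with some $G_{aaa}\ne0$, or with
non-symmetric $G$, are not covered.
\end{remark}

\subsection*{Organization of the article}
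Section~\ref{s:prelim} describes the generator on Wiener chaos and introduces the seminorm.
The iteration is carried out in Section~\ref{s:core}, and its outcome is Theorem~\ref{t:iter}. The
main results are deduced from it in Section~\ref{s:main}. Appendix~\ref{app:heur} contains the
heuristic behind \eqref{e:z} and is not used in the proofs.

\subsection*{Notation}
Momenta belong to $\frac{2\pi}L\Z$, and $\int\dd q$ stands for $L^{-1}\sum_q$. An interval of length
$r$ thus has measure $r/(2\pi)+O(1/L)$. We write $x\lesssim y$ for $x\le Cy$, and $x\asymp y$ for
$x\lesssim y\lesssim x$. The constant may depend on $\nu,v,G$, on the exponents in play, and on the
parameters $n$ and $K$ below. It never depends on $L$, $\Lambda$, $\lambda$, $\omega$, on the scales
$k,\sigma,r$, or on the kernels. The \emph{dyadic pieces} of a kernel with respect to a variable $p$ are its
restrictions to the sets $\{r<|p|\le2r\}$, where $r$ runs through a geometric sequence of ratio $2$.

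\section{Preliminaries}\label{s:prelim}

\subsection{The generator on Wiener chaos}

The generator of \eqref{e:reg} is $\cL_0+\cA$. Here $\cL_0$ is the Ornstein--Uhlenbeck generator
obtained for $v=0$ and $G=0$, and $\cA$ is the derivative along the remaining drift. This drift is
divergence free. By the symmetry of $G$ it is also orthogonal to $\phi$ in $L^2$. Consequently the solution does
not explode, the Gaussian initial law is invariant, and the time reversal of the stationary process has generator
$\cL_0-\cA$.

Let $X:=\{1,\dots,N\}\times\{q:|q|\le\Lambda\}$. We call $(a,q)\in X$ a \emph{particle} of
\emph{species} $a$ and \emph{momentum} $q$. A \emph{kernel} is a function $f:X^n\to\mathbb C$, $n\ge1$,
extended by zero to larger momenta, and $\|f\|$ is its $L^2$ norm. For a test function $\psi=\Pi\psi$ with
$N$ components, set $\phi(\psi):=\sum_a\int\psi_a\phi_a\,\dd x$ and
$\hat\psi(a,q):=\int\psi_a(x)e^{-\ii qx}\dd x$. The Wiener--It\^o integral $I_n$ is the linear map that
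sends $\hat\psi_1\otimes\dots\otimes\hat\psi_n$ to the Wick product
$:\!\phi(\psi_1)\cdots\phi(\psi_n)\!:$. It satisfies $\E|I_n(f)|^2\le n!\|f\|^2$, with equality
for symmetric $f$, and it is unchanged when the variables of $f$ are permuted
\cite[Chapter 1]{Nua}. We do not symmetrise kernels, and we permute their variables freely.

Two operations on kernels will appear. The first \emph{splits} the $i$-th particle into two daughters,
\[
(\Spl_if)\big(\dots,(b,p),(c,p'),\dots\big):=\ii(p+p')\sum_aG_{abc}\,f\big(\dots,(a,p+p'),\dots\big).
\]
The second \emph{merges} the particles $i$ and $j$. Writing these two first, and $y$ for the others,
\[
(\Mer_{ij}f)\big((a,s),y\big):=\ii s\sum_{b,c}G_{abc}\int f\big((b,p),(c,s-p),y\big)\,\dd p .
\]
Set $A_+:=\sum_i\Spl_i$ and $A_-:=2\sum_{i<j}\Mer_{ij}$. Given a frequency $\omega\in\R$, the
\emph{detuning} of a configuration $((a_i,q_i))_{i\le n}$ is
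\[
\delta:=\sum_{i=1}^nv_{a_i}q_i-\omega .
\]
The next formula is the analogue for \eqref{e:reg} of those in \cite{GP,CET}.

\begin{lemma}\label{l:gen}
For every kernel $f$ on $X^n$,
\[
(\cA-\ii\omega)I_n(f)=I_n(\ii\delta f)+I_{n+1}(A_+f)+I_{n-1}(A_-f).
\]
\end{lemma}

\begin{proof}
By linearity take $f=\hat\psi_1\otimes\dots\otimes\hat\psi_n$. As $\cA$ is a first order operator,
\[
\cA I_n(f)=\sum_i\big(\cA\phi(\psi_i)\big):\!\prod_{j\ne i}\phi(\psi_j)\!:\,,\qquad
\cA\phi(\psi)=\phi(v\,\partial_x\psi)+I_2(\Spl_1\hat\psi).
\]
No Wick constant appears in the second identity because $\int\partial_x\psi=0$. Now expand the products by
Wick's formula. The terms without contractions give $\ii(\delta+\omega)f$ and $A_+f$. The contractions of
the transport terms cancel in pairs, by integration by parts. Contracting once the quadratic term of
$i$ with $j$, and that of $j$ with $i$, gives the test function with components
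$2\Pi\sum_{b,c}G_{abc}\partial_x(\psi_{i,b}\psi_{j,c})$. This yields $2\Mer_{ij}f$. The double contractions among
three given indices $i,j,l$ add up to $2\sum G_{abc}\int\partial_x(\psi_{i,a}\psi_{j,b}\psi_{l,c})=0$.
\end{proof}

\subsection{The spectral seminorm}

For a polynomial $u$ of the field, let $\mu_u$ be the positive measure with
$\E[u(\phi_t)\overline{u(\phi_0)}]=\int e^{\ii\theta t}\mu_u(\dd\theta)$. For $\lambda>0$ and
$\omega\in\R$ define
\begin{equation}\label{e:star}
\|u\|_*^2:=\int\frac{\lambda\,\mu_u(\dd\theta)}{\lambda^2+(\theta-\omega)^2}
=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}\,
\E\Big|\int_0^te^{-\ii\omega s}u(\phi_s)\,\dd s\Big|^2\dd t .
\end{equation}
The second expression shows that $\|\cdot\|_*$ is a seminorm. Inside it, and when evaluating at $\phi_t$, we
identify a kernel $f$ with $I_n(f)$. We also set
\[
\cE(f):=\Big\|\Big(\sum_iq_i^2\Big)^{1/2}f\Big\|^2,\qquad
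\|f\|_\pm:=\Big\|\Big(\lambda+\sum_iq_i^2\Big)^{\pm1/2}f\Big\| .
\]
The following lemma contains all that we need to know about the dynamics. Its proof is the
forward-backward martingale argument, used for the Burgers equation in \cite{GJ}.

\begin{lemma}\label{l:star}
Let $f$ be a kernel on $X^n$ and $g:=\ii\delta f+A_+f+A_-f$. Then
\begin{align}
\|f\|_*&\lesssim\|f\|_-,\label{e:minus}\\
\|g\|_*&\lesssim\|f\|_+,\label{e:plus}\\
\E\big|e^{-\ii\omega t}f(\phi_t)-f(\phi_0)\big|^2&\lesssim\lambda^{-1}\big(\|g\|_*^2+\cE(f)\big),
\qquad0\le t\le2/\lambda.\label{e:incr}
\end{align}
\end{lemma}

\begin{proof}
On kernels, $-\cL_0$ acts as $\sum_iq_i^2\nu^{(i)}$, where $\nu^{(i)}$ is the matrix $\nu$ applied to the
$i$-th species index. The quadratic forms of $(\lambda-\cL_0)^{\pm1}$ at $I_n(f)$ are therefore
$\lesssim\|f\|_\pm^2$.

Let $u$ be a polynomial. Apply It\^o's formula to $e^{-\ii\omega s}u(\phi_s)$ on $[0,t]$, once forwards
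and once backwards in time. The sum and the difference of the two identities read
\begin{align}
\int_0^te^{-\ii\omega s}\cL_0u(\phi_s)\,\dd s&=-\tfrac12(M+M'),\notag\\
\int_0^te^{-\ii\omega s}(\cA-\ii\omega)u(\phi_s)\,\dd s
&=e^{-\ii\omega t}u(\phi_t)-u(\phi_0)-\tfrac12(M-M'),\label{e:fb}
\end{align}
where $\E|M|^2=\E|M'|^2=2t\,\E[\bar u(-\cL_0)u]$. The first gives
$\|\cL_0u\|_*^2\le\E[\bar u(-\cL_0)u]$. Also $\|\lambda u\|_*^2\le\lambda\E|u|^2$ by \eqref{e:star}.
Taking $u=(\lambda-\cL_0)^{-1}I_n(f)$ we obtain \eqref{e:minus}. Taking $u=I_n(f)$ in \eqref{e:fb} and using
Lemma~\ref{l:gen} we obtain \eqref{e:plus}. Finally \eqref{e:incr} follows from \eqref{e:fb}, since for
$t\le2/\lambda$
\[
\E\Big|\int_0^te^{-\ii\omega s}g(\phi_s)\,\dd s\Big|^2
\le\int\min\Big\{t^2,\frac4{(\theta-\omega)^2}\Big\}\mu_g(\dd\theta)\lesssim\lambda^{-1}\|g\|_*^2.\qedhere
\]
\end{proof}

We will often use \eqref{e:plus} in the following form. If $\delta\ne0$ on the support of a kernel $h$, then
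\begin{equation}\label{e:divide}
\|h\|_*\lesssim\|W\|_++\|A_+W\|_*+\|A_-W\|_*,\qquad W:=\frac h{\ii\delta}.
\end{equation}

\subsection{A priori estimates}

Fix a configuration and consider the set of momenta $t$ such that replacing $(q_i,q_j)$ by $(q_i+t,q_j-t)$
gives a point of the support of $f$. The supremum over configurations of the measure of this set is the
\emph{width} of the pair $(i,j)$ in $f$. If $\sigma\gtrsim1/L$, the width is $\lesssim\sigma$ as soon as
one of the following holds throughout the support of $f$:
\begin{equation}\label{e:width}
|q_i|\lesssim\sigma,\qquad\text{or}\qquad a_i\ne a_j\ \text{ and }\ |\delta|\lesssim\sigma .
\end{equation}
In the second case this is because the replacement changes $\delta$ by $(v_{a_i}-v_{a_j})t$.

\begin{lemma}\label{l:bare}
Let $f$ be a kernel on $X^n$.
\begin{enumerate}
\item[(a)] $\|\Spl_if\|_-\lesssim\big\|\,q_i\,(\lambda+\max_jq_j^2)^{-1/4}f\big\|$.
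\item[(b)] If the pair $(i,j)$ has width $\lesssim\sigma$ in $f$, then
$\|\Mer_{ij}f\|_-^2\lesssim\sigma\|f\|^2$.
\item[(c)] Let $\lambda+1/L\lesssim r\lesssim1$. If $|\delta|\gtrsim r$ and $\max_j|q_j|\lesssim r$ on
the support of $f$, then $\|f\|_*^2\lesssim r^{-1}\|f\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $m:=\max_j|q_j|$, and let $p$ be the momentum of one daughter. After the splitting, the sum of the
squared momenta is $\gtrsim m^2+p^2$. If $q_i\ne0$ then $m\ge2\pi/L$, so that
$\int(\lambda+m^2+p^2)^{-1}\dd p\lesssim(\lambda+m^2)^{-1/2}$.

(b) The factor $s$ in $\Mer_{ij}$ is compensated by the weight in $\|\cdot\|_-$. It remains to apply the
Cauchy--Schwarz inequality to the integral over $p$.

(c) Use \eqref{e:divide} with $h=f$, so that $\|W\|\lesssim r^{-1}\|f\|$. By \eqref{e:minus}, (a) and (b), each of the three
terms on the right is $\lesssim r^{1/2}\|W\|$.
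\end{proof}

\section{The damping of the modes}\label{s:core}

\subsection{An iteration for the damping rates}

If a mode is damped at rate $\Gamma$, its spectral density should be at most of order $1/\Gamma$, and that of the
nonlinear force acting on it should be at most of order $\Gamma$. We turn these two statements into a lower and an upper
bound on the damping. For the iteration to close, they have to hold in the presence of other
particles. The upper bound is formulated for the following kernels.

\begin{definition}\label{d:adm}
Let $K\ge1$, $k\in(0,1]$ and $0\le\sigma\le k$. A kernel $F$ is \emph{$(k,\sigma)$-admissible}, with constant $K$, if
the following holds on its support. The species of each particle is fixed, and $|\delta|\le K\sigma$.
The indices are divided into a non-empty set of \emph{hard} particles, with $k/K\le|q_i|\le Kk$, and a set of
\emph{soft} particles, with $|q_i|\le K\sigma$. Finally, $F$ is of one of two types:
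\begin{enumerate}
\item[(I)] there are exactly two hard particles, they have the same species, and the sum of their momenta
has modulus at most $K\sigma$;
\item[(II)] every pair of particles has width at most $K\sigma$.
\end{enumerate}
\end{definition}

\begin{definition}\label{d:bounds}
Let $\alpha,\beta\in\R^N$. The estimates below are required for every $n$ and $K$, uniformly in
\[
k\in(0,1],\qquad L\ge k^{-2},\qquad\Lambda\ge1,\qquad0<\lambda\le k,\qquad\omega\in\R .
\]
We say that $\LB(\beta)$ holds if, for every species $a$,
\[
\|f\|_*^2\lesssim k^{-\beta_a}\|f\|^2
\]
for all kernels $f$ on $X^n$ supported in $\{a_1=a,\ |q_1|\ge k/K,\ \max_j|q_j|\le Kk\}$.
We say that $\UB(\alpha)$ holds if
\[
\|A_+F\|_*^2\lesssim\Big(\max_{i\text{ hard}}k^{\alpha_{a_i}}+\sigma\Big)\|F\|^2
\]
for all $\sigma\in[0,k]$ and all kernels $F$ on $X^n$ that are $(k,\sigma)$-admissible with constant $K$.
\end{definition}

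Informally, $\LB(\beta)$ and $\UB(\alpha)$ say that the damping rate of species $a$ at momentum $k$ lies
between $k^{\beta_a}$ and $k^{\alpha_a}$. By \eqref{e:minus} and Lemma~\ref{l:bare}(a),
\begin{equation}\label{e:base}
\LB(2,\dots,2)\quad\text{and}\quad\UB(1,\dots,1)\quad\text{hold.}
\end{equation}
For $\gamma\in(0,1]$, call a pair $(\alpha,\beta)$ \emph{$\gamma$-good} if $\UB(\alpha)$ and $\LB(\beta)$
hold and, for all $a$,
\[
1\le\alpha_a\le z_a\le\beta_a\le2,\qquad\beta_a-\alpha_a\le\gamma .
\]

\begin{theorem}\label{t:iter}
If $(\alpha,\beta)$ is $\gamma$-good, then $(\alpha',\beta')$ is $\frac45\gamma$-good, where
\begin{equation}\label{e:rec}
\alpha_a':=\min\Big\{2-\frac\gamma2,\ \min_{b\in\cI_a}\frac{2(1+\alpha_b)}{\alpha_b+\beta_b}\Big\},\qquad
\beta_a':=\min\Big\{2,\ \min_{b\in\cI_a}\frac{2(1+\beta_b)}{\alpha_b+\beta_b}\Big\}.
\end{equation}
Consequently a $\gamma$-good pair exists for every $\gamma\in(0,1]$.
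\end{theorem}

\begin{remark}
In the setting of Corollary~\ref{c:main}(i), the first intervals $[\alpha_a,\beta_a]$ are
\[
[1,2],\quad[\tfrac43,2],\quad[\tfrac75,\tfrac95],\quad[\tfrac32,\tfrac74],\quad[\tfrac{20}{13},\tfrac{22}{13}].
\]
Their midpoints are $\frac32,\frac53,\frac85,\frac{13}8,\frac{21}{13}$. Each step uses the previous bounds with
one more particle and a larger $K$. A given accuracy is reached after finitely many steps, so the dependence of the
constants on $n$ and $K$ plays no role.
\end{remark}

For the rest of this section we fix a $\gamma$-good pair $(\alpha,\beta)$, as well as $n$ and $K$. By
\eqref{e:base} we may assume that $k$ is smaller than a constant depending on these data. Set
\[
c_0:=\frac1{4K}\min\Big\{1,\min_{a\ne b}|v_a-v_b|\Big\},\qquad R_b:=k^{2/(\alpha_b+\beta_b)} .
\]
The number $R_b$ is the momentum of those pairs of species $b$ that we use to damp a particle of momentum $k$. Since
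$\frac52\le\alpha_b+\beta_b\le4$ and $\alpha_b\le\beta_b\le2$, we have
\begin{equation}\label{e:R}
k^{4/5}\le R_b\le k^{1/2},\qquad k^2=R_b^{\alpha_b+\beta_b},\qquad\lambda+k+R_b^2\lesssim R_b^{\alpha_b}.
\end{equation}
In particular $1/L\ll k\ll R_b\ll1$, so the cut-off $\Lambda$ does not affect momenta of order $R_b$ or less.

\subsection{The lower bound}

\begin{lemma}\label{l:LB}
$\LB(\beta')$ holds.
\end{lemma}

\begin{proof}
Let $f$ be as in the definition of $\LB$, with $a_1=a$. Let $b\in\cI_a$ and $R:=R_b$. In view of \eqref{e:base}, it
suffices to prove that
\begin{equation}\label{e:LBgoal}
\|f\|_*^2\lesssim R^{-1-\beta_b}\|f\|^2 .
\end{equation}
Note that $k^{-1}\le R^{-\beta_b}\le R^{-1-\beta_b}$. Hence Lemma~\ref{l:bare}(c) takes care of the part of $f$ where
$|\delta|>c_0k$, and we may assume that $|\delta|\le c_0k$ on the support of $f$.

We write $f$ as the result of a merging. Let $m\asymp R$ be the measure of $[R,2R]$. Define a kernel $Q$ on
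$X^{n+1}$, vanishing unless its first two particles have species $b$, by
\[
Q\big((b,p),(b,q-p),y\big):=\frac{\one_{[R,2R]}(p)}{2\ii q\,G_{abb}\,m}\,f\big((a,q),y\big).
\]
Then $\|Q\|^2\lesssim k^{-2}R^{-1}\|f\|^2$. Moreover $2\Mer_{12}Q=f+f'$, where
\[
f'\big((a',q),y\big):=\one_{a'\ne a}\,\frac{G_{a'bb}}{G_{abb}}\,f\big((a,q),y\big).
\]
Changing the species from $a$ to $a'$ changes the detuning by $(v_{a'}-v_a)q$, whose modulus is at least $4c_0k$.
So $\|f'\|_*^2\lesssim k^{-1}\|f\|^2$ by Lemma~\ref{l:bare}(c). By \eqref{e:plus} applied to $Q$,
\[
\|f+f'\|_*\lesssim\|Q\|_++\|\delta Q\|_*+\|A_+Q\|_*+\sum_{\{i,j\}\ne\{1,2\}}\|\Mer_{ij}Q\|_* .
\]
On the support of $Q$ we have $|\delta|\lesssim k$, and $Q$ is $(R,k)$-admissible of type I. Therefore
\begin{align*}
\|Q\|_+^2&\lesssim(\lambda+R^2)\|Q\|^2,&
\|\delta Q\|_*^2&\lesssim k^2R^{-\beta_b}\|Q\|^2,\\
\|A_+Q\|_*^2&\lesssim(R^{\alpha_b}+k)\|Q\|^2,&
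\|\Mer_{ij}Q\|_*^2&\lesssim k\|Q\|^2 .
\end{align*}
The second and third bounds are $\LB(\beta)$ and $\UB(\alpha)$ at scale $R$. The last one, for the off-diagonal terms, is
Lemma~\ref{l:bare}(b): any pair other than $\{1,2\}$ contains a particle of momentum $O(k)$. By
\eqref{e:R} all four quantities are
$\lesssim R^{\alpha_b}\|Q\|^2\lesssim R^{-1-\beta_b}\|f\|^2$. This proves \eqref{e:LBgoal}.
\end{proof}

\subsection{The upper bound}

In this subsection $F$ is $(k,\sigma)$-admissible with constant $K$, and
\begin{equation}\label{e:sigma}
\|F\|=1,\qquad k^2\le\sigma\le c_0k/K .
\end{equation}
We split a hard particle $i$ of $F$, of species $a$ and momentum $q$, into daughters $(b,p)$ and $(c,p')$,
where $p+p'=q$. We write $\delta_0$ for the detuning before the splitting and $\delta$ for the detuning after it. Thus
$|\delta_0|\le K\sigma\le c_0k$, and
\begin{equation}\label{e:det}
\delta=\delta_0+v_bp+v_cp'-v_aq .
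\end{equation}
We first consider $b=c$, which gives the main contribution.

\begin{lemma}\label{l:equal}
Let $b\in\cI_a$, and let $h$ be the component of $\Spl_iF$ in which both daughters have species $b$. Then
$\|h\|_*^2\lesssim R_b^{1+\alpha_b}$.
\end{lemma}

\begin{proof}
Write $R:=R_b$. Since $G_{aaa}=0$, we have $b\ne a$. So $\delta=\delta_0+(v_b-v_a)q$ has modulus $\asymp k$
and does not depend on $p$. Within the cut-off, $h=\ii qG_{abb}F$ does not depend on $p$ either. In particular
\begin{equation}\label{e:hp}
\|h\one_{|p|\le r}\|^2\lesssim k^2r,\qquad r\ge k .
\end{equation}
Let $\chi(p):=\one_{|p|\le R}-\kappa\one_{R<|p|\le2R}$, where $\kappa\asymp1$ is chosen so that
$\int\chi(p)\,\dd p=0$.

The kernel $(1-\chi)h$ is supported in $\{|p|>R\}$. By \eqref{e:hp} and $\LB(\beta)$, its dyadic piece at
scale $r\in[R,1]$ has $\|\cdot\|_*^2\lesssim k^2r^{1-\beta_b}$. Its part with $|p|>1$ has
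$\|\cdot\|_-^2\lesssim k^2$. As $\beta_b\ge3/2$, the sum over $r$ is geometric, and
\[
\|(1-\chi)h\|_*^2\lesssim k^2R^{1-\beta_b}=R^{1+\alpha_b}.
\]

To $\chi h$ we apply \eqref{e:divide}, with $W:=\chi h/(\ii\delta)$. We have $\|W\|^2\lesssim R$, and so
$\|W\|_+^2\lesssim(\lambda+R^2)R$. Merging the two daughters in $W$ gives zero, because $\int\chi=0$. Every other pair
contains a particle of momentum $O(k)$. Hence $\|A_-W\|_*^2\lesssim kR$ by Lemma~\ref{l:bare}(b).

It remains to bound $A_+W$. The part of $W$ with $|p|\le2Kk$ has squared norm $\lesssim k$. By
Lemma~\ref{l:bare}(a), its image under $A_+$ has $\|\cdot\|_*^2\lesssim k^2$. For $2Kk\le r\le2R$, the dyadic
piece $W_r$ of $W$ is $(r,k)$-admissible of type I, with the two daughters as its hard particles. Since
$\|W_r\|^2\lesssim r$, the bound $\UB(\alpha)$ gives $\|A_+W_r\|_*^2\lesssim(r^{\alpha_b}+k)r$. Summing over $r$,
we get $\|A_+W\|_*^2\lesssim(R^{\alpha_b}+k)R$. By \eqref{e:R}, all these terms are $\lesssim R^{1+\alpha_b}$.
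\end{proof}

We turn to $b\ne c$. Let $h$ be the component of $\Spl_iF$ in which the daughters have species $(b,c)$,
with one exception. Suppose that $F$ is of type I, with hard particles $1$ and $2$, and that one daughter has species
$a$. Call $c$ the species of the other daughter. There are four such components, corresponding to the choice of the
hard particle and of the order of the daughters. In this \emph{exceptional case} we let $h$ be their sum.
Placing the particle $(c,p')$ last and omitting the species,
\begin{equation}\label{e:exc}
h(q_1,q_2,y,p')=2\ii G_{aac}\big[(q_1+p')F(q_1+p',q_2,y)+(q_2+p')F(q_1,q_2+p',y)\big].
\end{equation}
The two terms are kept together because of a cancellation between them.

\begin{lemma}\label{l:mixed}
For $b\ne c$ and $h$ as above, $\|h\|_*^2\lesssim k^{2-\gamma/2}+\sigma$.
\end{lemma}

\begin{proof}
By \eqref{e:det},
\begin{equation}\label{e:pp}
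(v_b-v_c)p=\delta-\delta_0-(v_c-v_a)q,\qquad(v_c-v_b)p'=\delta-\delta_0-(v_b-v_a)q .
\end{equation}
For a given configuration before the splitting, the condition $|\delta|\le r$ therefore confines $p$ to an
interval of length $O(r)$. Hence
\begin{equation}\label{e:hd}
\|h\one_{|\delta|\le r}\|^2\lesssim k^2r,\qquad r\ge k^2 .
\end{equation}
We decompose $h$ according to the size of $\delta$.

\smallskip\noindent\emph{Step 1: small and large detuning.}
The sum of the squared momenta is $\gtrsim k^2$ on the support of $h$. By \eqref{e:hd}, the part with
$|\delta|\le\sigma\vee\lambda$ has
\[
\|\cdot\|_-^2\lesssim\frac{k^2(\sigma\vee\lambda)}{\lambda+k^2}\lesssim\sigma .
\]
Remove this part from $h$. On a dyadic piece with $|\delta|\asymp r\in[c_0k,1]$, all momenta are $O(r)$ by
\eqref{e:pp}. So this piece has $\|\cdot\|_*^2\lesssim k^2$, by Lemma~\ref{l:bare}(c) and \eqref{e:hd}. Where
$|\delta|>1$ we have $|p|\gtrsim1$, and that part has $\|\cdot\|_-^2\lesssim k^2$. Altogether the region
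$|\delta|>c_0k$ has $\|\cdot\|_*^2\lesssim k^2|\log k|^2\lesssim k^{2-\gamma/2}$.

\smallskip\noindent\emph{Step 2: the resonant window.}
We are left with the region $\sigma\vee\lambda<|\delta|\le c_0k$. There $|\delta-\delta_0|\le2c_0k$, while
$|(v_{a'}-v_a)q|\ge4c_0k$ for $a'\ne a$. By \eqref{e:pp}, a daughter then has momentum of modulus
$\asymp k$, unless the other daughter has species $a$, in which case it has momentum $O(|\delta|)$.
We declare hard the daughters of the first kind and the hard particles of $F$ that were not split. At least one
daughter is hard, since $b\ne c$.

Among the species of the hard particles, let $d$ be one for which $\alpha_d$ is smallest, and set
$\rho:=k^{\beta_d-\gamma/2}$. By $\LB(\beta)$ for the species $d$ and by \eqref{e:hd}, the part of our region where
$|\delta|\le\rho$ has
\[
\|\cdot\|_*^2\lesssim k^{-\beta_d}k^2\rho=k^{2-\gamma/2}.
\]

\smallskip\noindent\emph{Step 3: the remaining pieces.}
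Let $h_r$ be a dyadic piece of what remains, so that $|\delta|\asymp r$ and
$\sigma\vee\lambda\vee\rho\le r\le c_0k$. Set $W:=h_r/(\ii\delta)$. Then $\|W\|^2\lesssim k^2/r$. We claim
that $W$ is $(k,r)$-admissible. The conditions on the momenta were checked in Step 2, and only the type has to be
identified.
\begin{itemize}
\item Suppose that $F$ is of type II. The pair of daughters has width $\lesssim r$ by \eqref{e:width}.
Transferring momentum between a daughter and another particle $j$ amounts to transferring it between $i$ and $j$ in $F$.
So such a pair has width at most $K\sigma$, and the same holds for pairs that contain no daughter. Hence $W$ is of type II.
\item Suppose that $F$ is of type I and $a\notin\{b,c\}$. The three hard particles of $W$ have distinct species.
By \eqref{e:width} all pairs have width $\lesssim r$, and $W$ is of type II.
\item In the exceptional case the two hard particles have species $a$ and total momentum $O(r)$. Hence $W$ is of
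type I.
\end{itemize}
By $\UB(\alpha)$, and since $\lambda+k^2\lesssim r$,
\begin{equation}\label{e:Wplus}
\|A_+W\|_*^2+\|W\|_+^2\lesssim(k^{\alpha_d}+r)\frac{k^2}r .
\end{equation}

Next we show that $\|A_-W\|_*^2\lesssim k^2$. For pairs of width $\lesssim r$ this follows from Lemma~\ref{l:bare}(b).
The only other pair is the hard pair in the exceptional case. There $\delta$ depends on $q_1,q_2$ only through
$s=q_1+q_2$, and is therefore constant in the integral defining $\Mer_{12}W$. Shifting the variable in the first
term of \eqref{e:exc}, we find
\[
\int h(t,s-t,y,p')\,\dd t=2\ii G_{aac}\,(s+p')\int F(t,s+p'-t,y)\,\dd t .
\]
Now $|s+p'|\le K\sigma$ because $F$ is of type I, and $t$ ranges over a set of measure $\lesssim k$. For
fixed $s+p'$ and $y$, the variable $p'$ ranges over a set of measure $\lesssim r$. As in
Lemma~\ref{l:bare}(b), it follows that
\[
\|\Mer_{12}W\|_-^2\lesssim r^{-2}\cdot\sigma^2\cdot k\cdot r\le k^2,
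\]
where we used $\sigma\le r$ and $\sigma\le k$.

Combining this with \eqref{e:Wplus} and \eqref{e:divide} gives $\|h_r\|_*^2\lesssim k^{2+\alpha_d}/r+k^2$. There are
$O(|\log k|)$ pieces, all with $r\ge\rho$. Therefore
\[
\Big\|\sum_rh_r\Big\|_*^2\lesssim\frac{k^{2+\alpha_d}}\rho+k^2|\log k|^2\lesssim k^{2-\gamma/2},
\]
because $\beta_d-\alpha_d\le\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:iter}]
The bound $\LB(\beta')$ is Lemma~\ref{l:LB}. To prove $\UB(\alpha')$, let $F$ be $(k,\sigma)$-admissible with
$\|F\|=1$. As $\alpha_a'\le2$, we may replace $\sigma$ by $\sigma\vee k^2$. If $\sigma>c_0k/K$, the claim
follows from \eqref{e:base}. So we may assume \eqref{e:sigma}. For a soft particle $i$,
Lemma~\ref{l:bare}(a) gives $\|\Spl_iF\|_*^2\lesssim\sigma^2/k\le\sigma$. The rest of $A_+F$ is a finite sum of
kernels covered by Lemmas~\ref{l:equal} and~\ref{l:mixed}. Since
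$R_b^{1+\alpha_b}=k^{2(1+\alpha_b)/(\alpha_b+\beta_b)}$, we obtain $\UB(\alpha')$.

We now check the inequalities between the exponents. On $[1,2]^2$, the function $2(1+x)/(x+y)$ is
non-decreasing in $x$ and non-increasing in $y$. The opposite holds for $2(1+y)/(x+y)$. Comparing
$(\alpha_b,\beta_b)$ with $(1,2)$ and with $(z_b,z_b)$ gives
\[
\frac43\le\frac{2(1+\alpha_b)}{\alpha_b+\beta_b}\le1+\frac1{z_b}\le\frac{2(1+\beta_b)}{\alpha_b+\beta_b}.
\]
By \eqref{e:z} and \eqref{e:rec}, it follows that $1\le\alpha_a'\le z_a\le\beta_a'\le2$. If
$\alpha_a'=2-\gamma/2$, then $\beta_a'-\alpha_a'\le\gamma/2$. Otherwise the minimum defining $\alpha_a'$ is
attained at some $b\in\cI_a$, and
\[
\beta_a'-\alpha_a'\le\frac{2(\beta_b-\alpha_b)}{\alpha_b+\beta_b}\le\frac45\gamma .
\]
The last assertion of the theorem follows by iterating from the $1$-good pair in \eqref{e:base}.
\end{proof}

\section{Proof of the main results}\label{s:main}

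It is enough to consider $\eps\le1/3$. We fix $\gamma:=\eps/8$ and a $\gamma$-good pair $(\alpha,\beta)$.

\subsection{The bulk diffusivity: proof of Theorem~\ref{t:D}}

Take $\omega=0$. By \eqref{e:star}, $\cD_a(\lambda)=\nu_{aa}+\|J_a\|_*^2$. We have $J_a=I_2(j)$, with the symmetric kernel
\[
j\big((b,p),(c,p')\big)=L^{1/2}G_{abc}\one_{p+p'=0}.
\]
Note that $\|j\one_{|p|\le r}\|^2\lesssim r$ for $r\ge\lambda$.

\smallskip\noindent\emph{Upper bound.}
The part of $j$ with $|p|>1$ has $\|\cdot\|_-\lesssim1$. Consider a component with $b\ne c$, on which
$\delta=(v_b-v_c)p$. Its part with $|p|\le\lambda$ has $\|\cdot\|_-\lesssim1$. Each of its dyadic pieces with
$\lambda\le r\le1$ has $\|\cdot\|_*\lesssim1$, by Lemma~\ref{l:bare}(c). Such components therefore have
$\|\cdot\|_*^2\lesssim1+|\log\lambda|^2$.

Consider now a component with $b=c\in\cI_a$, and let $R:=\lambda^{1/z_b}\ge\lambda$. Its part with $|p|\le R$ has
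$\|\cdot\|_-^2\lesssim R/\lambda$. By $\LB(\beta)$, its dyadic piece at scale $r\in[R,1]$ has
$\|\cdot\|_*^2\lesssim r^{1-\beta_b}$. The whole component thus has
\[
\|\cdot\|_*^2\lesssim R/\lambda+R^{1-\beta_b}\lesssim\lambda^{1/z_b-1-\gamma}.
\]
Since $z_a\le2$ and $z_a\le1+1/z_b$, we conclude that
\begin{equation}\label{e:Dup}
\cD_a(\lambda)\lesssim\lambda^{z_a-2-\gamma}.
\end{equation}

\smallskip\noindent\emph{Lower bound.}
As $\cD_a\ge\nu_{aa}>0$, we may assume that $\cI_a\ne\emptyset$ and that $\lambda$ is small. Choose $b\in\cI_a$
with $z_a=1+1/z_b$. Write $\zeta:=z_b$ and $r:=\lambda^{1/\zeta+\eps}\ge\lambda$. Let $Q$ be the part of $J_a$ with
species $(b,b)$ and $r\le|p|\le2r$. Then
\[
\E[J_aQ]=\E[Q^2]\asymp r .
\]
We will show that this overlap comes from frequencies $|\theta|\le\lambda$.

Let $\Omega\ge\lambda$. By \eqref{e:star}, $\mu_{J_a}([-2\Omega,2\Omega])$ is at most $5\Omega$ times the value of
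$\|J_a\|_*^2$ at the parameter $\Omega$ in place of $\lambda$. Using \eqref{e:Dup} for $\Omega\le1$ and
\eqref{e:minus} for $\Omega\ge1$, we get
\begin{equation}\label{e:muJ}
\mu_{J_a}([-2\Omega,2\Omega])\lesssim
\begin{cases}\Omega^{1/\zeta-\gamma},&\lambda\le\Omega\le1,\\ \Omega^{1/2},&\Omega\ge1.\end{cases}
\end{equation}
The kernel of $Q$ has total momentum zero, so that $\delta Q=0$ and $A_-Q=0$. It is $(r,0)$-admissible of type I, and
$\cE(Q)\lesssim r^3$. By \eqref{e:incr},
\[
\mu_Q(|\theta|>\Omega)\lesssim\Omega\int_0^{2/\Omega}\E|Q(\phi_t)-Q(\phi_0)|^2\,\dd t
\lesssim\Omega^{-1}\big(\|A_+Q\|_*^2+r^3\big),
\]
where the seminorm is again taken at the parameter $\Omega$. For $\Omega\le r$, the right hand side is
$\lesssim r^{1+\alpha_b}/\Omega$ by $\UB(\alpha)$. In particular $\mu_Q(|\theta|>\Omega)\lesssim r^{\alpha_b}$ for all
$\Omega\ge r$. By Lemma~\ref{l:bare}(a), the right hand side is also $\lesssim r^3(\Omega^{-3/2}+\Omega^{-1})$.
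Taking the geometric mean of the last two bounds when $r\le\Omega\le1$, we arrive at
\begin{equation}\label{e:muQ}
\mu_Q(|\theta|>\Omega)\lesssim
\begin{cases}r^{1+\alpha_b}\Omega^{-1},&\lambda\le\Omega\le r,\\
r^{(3+\alpha_b)/2}\Omega^{-3/4},&r\le\Omega\le1,\\
r^3\Omega^{-1},&\Omega\ge1.\end{cases}
\end{equation}

Time shifts act unitarily on the $L^2$ space of the two-sided stationary process. The spectral theorem and the
Cauchy--Schwarz inequality give
\begin{equation}\label{e:CS}
r\lesssim\E[J_aQ]\le\big(\mu_{J_a}([-\lambda,\lambda])\,\E[Q^2]\big)^{1/2}+\Sigma,
\end{equation}
where
\[
\Sigma:=\sum_{\Omega=\lambda,2\lambda,4\lambda,\dots}
\big(\mu_{J_a}([-2\Omega,2\Omega])\,\mu_Q(|\theta|>\Omega)\big)^{1/2}.
\]
Since $1/\zeta\le2/3$, the product of \eqref{e:muJ} and \eqref{e:muQ} is a negative power of $\Omega$ in each of the three
ranges. Using $\alpha_b\ge\zeta-\gamma$, we obtain
\[
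r^{-2}\Sigma^2\lesssim\lambda^{1/\zeta-1-\gamma}\,r^{\zeta-1-\gamma}+r^{\zeta/2+1/\zeta-5/4-3\gamma/2}+r .
\]
The first term equals $\lambda^{(\zeta-1)\eps-\gamma(1+1/\zeta+\eps)}$, which is at most
$\lambda^{\eps/2-2\gamma}=\lambda^{\eps/4}$. The exponent in the second term is at least
$\sqrt2-\frac54-\frac1{16}>0$. Hence $\Sigma=o(r)$ as $\lambda\to0$, and \eqref{e:CS} yields
$\mu_{J_a}([-\lambda,\lambda])\gtrsim r$. Therefore
\[
\cD_a(\lambda)\ge\frac{\mu_{J_a}([-\lambda,\lambda])}{2\lambda}\gtrsim\frac r\lambda=\lambda^{z_a-2+\eps},
\]
which completes the proof.\qed

\subsection{The dynamical exponent: proof of Theorem~\ref{t:S} and Corollary~\ref{c:main}}

\begin{proof}[Proof of Theorem~\ref{t:S}]
We have $\hat\phi_a(k)=I_1(F)$, where $\|F\|=1$ and $F$ is supported at the single point $(a,-k)$.

Take $\omega=-v_ak$. Then $\delta F=0$ and $A_-F=0$, and $F$ is $(|k|,0)$-admissible of type II. Apply
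\eqref{e:incr} and $\UB(\alpha)$ with $\lambda=(t+|k|^{-1})^{-1}\le|k|$. The left hand side of \eqref{e:persist} is then
\[
\lesssim(t+|k|^{-1})\big(|k|^{\alpha_a}+k^2\big)\lesssim(t+|k|^{-1})|k|^{z_a-\gamma},
\]
which proves \eqref{e:persist}. If $|k|$ is small, this bound shows that the left hand side of \eqref{e:persist}
is at most $1/4$ for all $t\le|k|^{-z_a+\eps}$. For such $t$, the Cauchy--Schwarz inequality gives
$|e^{\ii v_akt}S_a(k,t)-1|\le1/2$. The lower bound in \eqref{e:tau} follows.

For the upper bound, $\LB(\beta)$ gives
\[
\int\frac{\lambda\,\mu_F(\dd\theta)}{\lambda^2+(\theta-\omega)^2}\lesssim|k|^{-\beta_a}
\qquad\text{for all }\omega\in\R\text{ and }0<\lambda\le|k|.
\]
The left hand side is $\pi$ times the Poisson integral of the probability measure $\mu_F$. Letting $\lambda\to0$,
we see that $\mu_F$ has a density $\varrho\lesssim|k|^{-\beta_a}$. As $S_a(k,\cdot)$ is the Fourier transform of $\mu_F$,
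Plancherel's theorem yields
\[
\tau_a(k)=\pi\int\varrho(\theta)^2\,\dd\theta\le\pi\|\varrho\|_\infty\lesssim|k|^{-z_a-\gamma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
The golden mean is a fixed point of $x\mapsto1+1/x$, and this map sends $F_{a+1}/F_a$ to $F_{a+2}/F_{a+1}$.
In both cases the stated exponents therefore solve \eqref{e:z}, whose solution in $[3/2,2]^N$ is unique. The
two-component example corresponds to $G_{122}=A$, $G_{112}=B$ and $G_{111}=G_{222}=0$, so that $\cI_1=\{2\}$ and
$\cI_2=\{1\}$.
\end{proof}

\appendix

\section{Mode coupling and the Fibonacci exponents: a heuristic}\label{app:heur}

We summarise the non-rigorous argument of \cite{Spo,SS,PSSS1}. Suppose that the mode $(b,p)$ is damped at rate
$\Gamma_b(p)\approx|p|^{z_b}$, and that four-point functions obey Wick's rule. For $b\neq a$, the term $G_{abb}\phi_b^2$
in the current of $\phi_a$ then contributes to $\Gamma_a(k)$ an amount proportional to
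\[
k^2\,\mathrm{Re}\int\frac{\dd p}{\ii(v_b-v_a)k+\Gamma_b(p)+\Gamma_b(k-p)}.
\]
The integral is dominated by those $p$ for which $\Gamma_b(p)\approx|k|$, that is, by $|p|\approx|k|^{1/z_b}\gg|k|$.
The contribution is of order $|k|^{1+1/z_b}$. For a term $\phi_b\phi_c$ with $b\ne c$, the denominator contains
$\ii(v_b-v_c)p$, and the contribution is only of order $k^2$. Keeping the largest term gives \eqref{e:z}.

The scale $R_b$ of Section~\ref{s:core} is $|k|^{1/z_b}$ with $z_b$ replaced by the midpoint of the interval
$[\alpha_b,\beta_b]$ known at that stage. Lemmas~\ref{l:LB} and~\ref{l:equal} replace the first computation above, and
Lemma~\ref{l:mixed} replaces the second. If $G_{aaa}\ne0$, the term with $b=a$ is dominated by $|p|\approx|k|$.
There is then no separation of scales, which is why our method does not apply to KPZ modes.

\end{document}
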